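\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\EE}{\mathbb E}
\newcommand{\sO}{\mathscr O}\newcommand{\sE}{\mathscr E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\bs}{\mathbf s}\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\Nklt}{Nklt}\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Pluricanonical maps of compact locally symmetric varieties}
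\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The aim of this article is to bound the weight of the automorphic forms needed to
realize a compact quotient of a bounded symmetric domain in projective space. We
show that for irreducible lattices one fixed weight gives a birational map in all
dimensions, and that a weight logarithmic in the dimension always gives an embedding.

Let $\Omega$ be a bounded symmetric domain of dimension $n$, let $\Gamma$ be a
torsion-free cocompact lattice in the identity component $\Aut^0(\Omega)$, and put
$X=\Gamma\backslash\Omega$. We call $X$ a \emph{compact locally symmetric variety}.
The classical theory of Poincar\'e series shows that $mK_X$ is very ample for
$m\gg0$. Effective versions are of two kinds. Hwang--To \cite{HT} and Yeung
\cite{Ye} reach small values of $m$ when the injectivity radius is large. The other
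results need no such hypothesis, but their bounds grow with $n$. Koll\'ar
\cite[Chapter 16]{Ko1} proved that $|mK_X|$ is birational for $m\geq 10^n$ on any
variety of general type with generically large algebraic fundamental group. The
theorem of Angehrn and Siu \cite{AS} gives a quadratic bound, and the recent proof of
Fujita's freeness conjecture \cite{OAI} gives freeness for $m\geq n+2$.

For abelian varieties the dimension plays no role, by Lefschetz's theorem. Nor does
it for varieties of general type and maximal Albanese dimension, whose tricanonical
map is birational \cite{JLT}. It is natural to ask whether the dimension can be
removed from Koll\'ar's theorem as well. Locally symmetric varieties are the basic
test case, and Albanese methods say nothing about most of them, since irreducible
lattices of higher rank have $b_1=0$. Our main result answers the question for all
irreducible lattices.

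\begin{theoremA}[Birationality in a fixed weight]
Let $X=\Gamma\backslash\Omega$ be a compact locally symmetric variety, with
$\Gamma$ irreducible. Then $|mK_X|$ defines a birational map for every
$m\geq 21000$.
\end{theoremA}

In classical terms, the field of automorphic functions is generated by quotients of
forms of a weight that depends on neither $\Omega$ nor $\Gamma$. Asking for an
embedding, and allowing reducible lattices, costs only a logarithm.

\begin{theoremB}[Very ampleness]
Let $X=\Gamma\backslash\Omega$ be a compact locally symmetric variety of
dimension $n$.
\begin{enumerate}
\item[(i)] $mK_X$ is very ample for $m\geq 210\log_2(2n)$.
\item[(ii)] If $\Omega$ is irreducible of rank $\rho$, then $mK_X$ is very ample for
$m\geq1000\log_2(2\rho)$.
\end{enumerate}
\end{theoremB}

For instance, $1000K_X$ is very ample on every smooth compact ball quotient.

Both theorems rest on a criterion for local positivity. Let $L$ be an ample divisor
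on a smooth projective $n$-fold $X$, and let $x\in X$. Denote by $\delta_q$ the least
degree $(L^q\cdot Z)$ of a $q$-dimensional subvariety $Z$ through $x$, and set
\[
\tau_q=\frac{q}{\delta_q^{1/q}},\qquad
\Sigma(L;x)=\sum_{1\leq 2^j\leq n}\max\{\tau_q\mid 2^j\leq q<2^{j+1},\ q\leq n\}.
\]
The method of Angehrn and Siu isolates $x$ at the cost $\tau_1+\dots+\tau_n$. We show
that one term from each dyadic block suffices.

\begin{theoremC}[A dyadic criterion]
For every $\epsilon>0$ there is an effective $\QQ$-divisor $\Delta\sim_\QQ cL$, with
$c<6\Sigma(L;x)+\epsilon$, whose non-klt locus has $x$ as an isolated point.
\end{theoremC}

The proof compares sizes of slices of a Newton--Okounkov semigroup \cite{KK,LM}. The
idea of minimizing an exponential sum of vanishing orders over bases and valuations,
and of applying the Brunn--Minkowski inequality at a minimizer, is due to \cite{OAI}.
Here we run it on a sequence of log canonical centres, halving the dimension each
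time. No statement of \cite{OAI} is assumed.

To apply Theorem~C one needs $\tau_q$ to be bounded. For Theorem~A it must even
decay as $q/n\to0$.

\begin{theoremD}[Degrees of subvarieties]
Let $Z$ be a $d$-dimensional subvariety of an $n$-dimensional compact locally
symmetric variety $X=\Gamma\backslash\Omega$.
\begin{enumerate}
\item[(i)] One has $(K_X^d\cdot Z)\geq d!/4^d$.
\item[(ii)] If $\Gamma$ is irreducible, $d\geq4$, and $Z$ passes through a very
general point, then
\[
(K_X^d\cdot Z)\geq\Big(\frac d{100}\Big)^d\Big(\frac nd\Big)^{d/7}.
\]
\end{enumerate}
\end{theoremD}

We expand $K_X^d$ in Schur classes of the compact dual. These have small denominators
on $X$, and the coefficients of the expansion are large. For (ii) we need every
Schubert class to have positive degree on $Z$, which we deduce from the Ax--Schanuel
theorem \cite{MPT}. Functional transcendence has been used in a similar way for Betti
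forms, see \cite{Gao}.

We do not settle the question for arbitrary varieties with large fundamental group.
For reducible lattices we obtain only the logarithmic bound. No attempt has been made
to optimize the constants.

The paper is arranged as follows. Section~1 collects standard material on pairs and
on compact duals. Theorem~C is proved in Section~2 and Theorem~D in Section~3.
Section~4 combines them with an argument on \'etale covers to give Theorems A and~B.

\section{Notation and introductory remarks}

We work over $\CC$, and subvarieties are closed and irreducible. A very general point
is a point outside a countable union of proper subvarieties. Euler's number is
written $\ee$.

\subsection{Singularities of pairs}\label{ss:pairs}
Let $X$ be smooth and projective, and let $L$ be ample. We write $\Nklt(X,\Delta)$
for the non-klt locus. Three standard facts will be used.

\emph{Tie-breaking} \cite[Proposition 8.7.1]{Ko2}. Suppose that
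$\Delta\sim_\QQ cL$ is log canonical but not klt at $x$. After an arbitrarily small
increase of $c$, one can modify $\Delta$ so that it is log canonical at $x$ and has
exactly one log canonical place whose centre contains $x$. This centre is the
minimal log canonical centre of the original pair at $x$.

\emph{General members} \cite[Section 9.2]{PAG}. Let $\fa$ be the base ideal of a
linear system, let $0<\gamma<1$, and let $G$ be $\gamma$ times a general member. Then
adding $G$ or $\fa^\gamma$ to a given boundary produces the same non-klt locus and
the same non-log-canonical locus.

\emph{Semicontinuity} \cite{DK}. The log canonical threshold is Zariski lower
semicontinuous as the point and the ideal vary in an algebraic family.

Suppose that $\Delta$ is log canonical on a neighbourhood $U$ of $x$, with exactly
one log canonical place $E$ over $U$, whose centre $Z$ contains $x$. On a log
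resolution $\mu\colon Y\to X$ write
\[
K_Y+E+B=\mu^*(K_X+\Delta),\qquad f=\mu|_E\colon E\to Z.
\]
For a quasi-monomial valuation $v$ on $E$, possibly trivial, let $A(v)$ be its log
discrepancy with respect to $(E,B|_E)$. Let $Z(v)\subseteq Z$ be the image of its
centre. If $x\in Z(v)$ and $v$ is non-trivial, then $A(v)>0$. We also allow the
initial case $\Delta=0$, $E=Z=X$, $B=0$, in which the next lemma is a tautology.

\begin{lemma}\label{lem:adj}
Let $G$ be an effective $\QQ$-divisor on $X$ whose support does not contain $Z$, and
let $z\in Z$.
\begin{enumerate}
\item[(i)] If $A(v)<v(f^*G)$ for some $v$ with $z\in Z(v)$, then $(X,\Delta+G)$ is
not log canonical at $z$.
\item[(ii)] If $z\in U$ and $A(v)>v(f^*G)$ for all divisorial $v$ with $z\in Z(v)$,
then $(X,(1-\epsilon)\Delta+G)$ is klt at $z$ for $0<\epsilon<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mu$ also resolves $G$. In case (i), a component of $B+\mu^*G$ of
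coefficient $>1$ meets $E\cap\mu^{-1}(z)$. In case (ii), no component of coefficient
$\geq1$ meets $E\cap\mu^{-1}(z)$. By the connectedness theorem
\cite[Theorem 5.48]{KM}, no such component meets $\mu^{-1}(z)$. Replacing $\Delta$ by
$(1-\epsilon)\Delta$ brings the coefficient of $E$ below one and raises no other
coefficient.
\end{proof}

\subsection{Compact duals}\label{ss:dual}
Write $\Omega=\Omega_1\times\dots\times\Omega_r$ with $\Omega_j$ irreducible, and
$G=\Aut^0(\Omega)$. Let $\Omega\subseteq\check\Omega$ be the Borel embedding into the
compact dual. The group $G_\CC$ acts transitively on $\check\Omega$, and so does its
compact form $G_u$. The stabilizer of a base point $o\in\Omega$ is the same compact
group $K_o$ in $G$ and in $G_u$.

A class $\alpha\in H^*(\check\Omega,\RR)$ has a unique $G_u$-invariant
representative. Its value at $o$ extends to a closed $G$-invariant form on $\Omega$,
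which defines a class $\alpha_X\in H^*(X,\RR)$. This is Hirzebruch's ring
homomorphism \cite{Hi}. Curvatures at $o$ change sign under the duality. Hence, if a
homogeneous bundle $\mathscr F$ descends to a bundle $\mathscr F_X$ on $X$, then
$c_k(\mathscr F_X)=c_k(\mathscr F^*)_X$. In particular $c_1(\check\Omega)_X=K_X$.

A class on $\check\Omega$ is \emph{effective} if it is a non-negative combination of
Schubert classes. Classes of subvarieties are effective, and so are products of
effective classes.

Each irreducible compact dual has a standard equivariant embedding in a Grassmannian
of subspaces of an $N$-dimensional irreducible representation $V$ of the simply
connected cover of its group. Let $\sE$ be the tautological subbundle. Then
$c_1(\check\Omega)=\iota\,c_1(\sE^*)$, with the following data.
\[
\begin{array}{c|c|c|c|c}
\check\Omega & n & N & \iota & \Lambda\\ \hline
\mathrm{Gr}(p,p+q) & pq & p+q & p+q & p\times q\text{ rectangle}\\
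\mathrm{OG}(g,2g),\ g\geq5 & g(g-1)/2 & 2g & g-1 & (g-1,\dots,2,1)\\
\mathrm{LG}(g,2g),\ g\geq2 & g(g+1)/2 & 2g & g+1 & (g,\dots,2,1)\\
Q^n,\ n\geq5 & n & n+2 & n & (n)\\
E_6/P_1 & 16 & 27 & 12 & (16)\\
E_7/P_7 & 27 & 56 & 18 & (27)
\end{array}
\]
In every row $N\leq3n$, $N\leq4\iota$ and $n\leq 2\rho\iota$, where $\rho$ is the
rank of $\Omega$.

The Schur classes $s_\lambda=s_\lambda(\sE^*)$ are pulled back from the Grassmannian.
They are therefore effective, and they vanish unless all hook lengths of $\lambda$ are
less than $N$. By the Pieri and hook length formulas,
\begin{equation}\label{eq:hook}
\frac{c_1(\check\Omega)^d}{d!}
=\sum_{|\lambda|=d}\frac{\iota^d}{H_\lambda}\,s_\lambda ,
\end{equation}
where $H_\lambda$ is the product of the hook lengths of $\lambda$.

\begin{remark}\label{rem:nonzero}
One has $s_\lambda\neq0$ for every partition $\lambda$ contained in the partition
$\Lambda$ of the table. Indeed, $s_\Lambda$ is the class of a point in the first row,
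and a power of the hyperplane class in the last three. In the second and third rows
it is a positive multiple of the top Chern class of the tangent bundle
$\wedge^2\sE^*$, respectively $S^2\sE^*$. So $s_\Lambda\neq0$. By Pieri's formula,
$s_\lambda\, c_1(\sE^*)^{n-|\lambda|}-s_\Lambda$ is effective.
\end{remark}

\section{Newton--Okounkov semigroups and isolated singularities}

\subsection{Halving the dimension of a centre}
In this section $X$ is any smooth projective variety. Theorem~C follows by iterating
the next statement.

\begin{proposition}\label{prop:cut}
Let $\Delta$ and $Z$ be as in \S\ref{ss:pairs}, with $d=\dim Z\geq1$. Let $t$ be a
rational number such that $t\geq3\tau_q$ whenever $d/2<q\leq d$. Then there are an
effective $\QQ$-divisor $G\sim_\QQ tL$ and $0<\epsilon<1$ such that the non-klt locus
of $(1-\epsilon)\Delta+G$ contains $x$ and has dimension at most $d/2$ at $x$.
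\end{proposition}

\begin{proof}[Proof of Theorem C]
Start with $\Delta=0$ and $d_0=n$. Apply Proposition~\ref{prop:cut}, multiply the
resulting divisor by its log canonical threshold at $x$, and break ties. This gives a
centre of dimension $d_1\leq d_0/2$. Repeat until the centre is the point $x$.

Up to an arbitrarily small error, step $j$ adds at most $3\tau_{q_j}$ to the
coefficient of $L$, for some $d_j/2<q_j\leq d_j$. The $q_j$ decrease, and
$q_{j+2}\leq d_j/4<q_j/2$. So each dyadic block contains at most two of them, and the
total is at most $6\Sigma(L;x)$ plus the error.
\end{proof}

The rest of the section proves Proposition~\ref{prop:cut}. Replacing $L$ by a
multiple, and dividing $t$ by the same number, we assume that $L$ is very ample.

\subsection{An exponential functional}
Let $V_k$ be the image of $H^0(X,kL)$ in $H^0(Z,kL)$, and let $N_k=\dim V_k=O(k^d)$.
For $s\in V_k$ we abbreviate $v(f^*s)$ to $v(s)$. Given a basis $\bs=(s_i)$ of $V_k$,
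put
\[
\Phi_k(v,\bs)=\sum_{i}\exp\Big(A(v)-\frac tk\,v(s_i)\Big).
\]
Call $v$ \emph{large} if $x\in Z(v)$ and $\dim Z(v)>d/2$. Let $\varphi_k$ be the
infimum of $\Phi_k(v,\bs)$ over all large $v$ and all bases $\bs$.

\begin{lemma}\label{lem:min}
One has $1\leq\varphi_k\leq N_k$, and the infimum is attained by a valuation that is
monomial on a log resolution of $(E,B|_E)$.
\end{lemma}

\begin{proof}
Since $V_k$ is base-point free, some $v(s_i)$ is zero. Hence
$\Phi_k(v,\bs)\geq\ee^{A(v)}\geq1$ for large $v$. The trivial valuation gives the
upper bound.

Fix $\bs$, and take a log resolution $E'\to E$ of $B|_E$ and the divisors of the
$f^*s_i$. Retract $v$ to the monomial valuation with the same values on the
components of the resulting normal crossing divisor \cite{JM}. This keeps the
$v(s_i)$, does not increase $A(v)$, and can only enlarge the centre. So we are
minimizing over finitely many closed orthants, one for each stratum whose image in
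$Z$ contains $x$ and has dimension $>d/2$. On each orthant the function is continuous
and proper, so it has a minimum.

This minimum depends only on the list of such strata, the log discrepancies, and the
multiplicities of the $s_i$. Bases form a variety. By resolving the generic member
and using noetherian induction, we can choose the resolutions so that only finitely
many sets of such data occur.
\end{proof}

\subsection{Slices of the semigroup at a minimizer}
The main step is to show that a minimizer can be improved by moving to a point of its
centre.

\begin{lemma}\label{lem:improve}
There are an integer $k$ and a subvariety $x\in Z'\subseteq Z$ with the following
property. For each $y$ in a dense open subset of $Z'$ there are a basis $\bs$ of $V_k$
and a valuation $v_y$ such that $y\in Z(v_y)$ and $\Phi_k(v_y,\bs)<\varphi_k$.
\end{lemma}

\begin{proof}
\emph{Choice of $k$.} Consider the integers $\lfloor(1+1/d)^j\rfloor$. We have
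$1\leq\varphi_k=O(k^d)$ and $(1+1/d)^d<\ee$. So infinitely many pairs $k'<k$ of
consecutive terms satisfy $\varphi_k\leq\ee\,\varphi_{k'}$. We take such a pair with
$k$ large, and note that $k-k'=(1+o(1))k/(d+1)$. All error terms below depend only on
$k$ and on the data fixed before the lemma.

Let $v$ attain $\varphi_k$. It is monomial, with weights $w_1,\dots,w_r>0$, along a
stratum $T$ of a log resolution $E'$. The case $r=0$ is allowed. Put $Z'=Z(v)$ and
$q=\dim Z'$, so that $d+1\leq2q$.

\emph{The semigroup.} Let $y\in Z'$ be general, and let $p$ be a general point of $T$
over $y$. Choose $\sigma_0,\dots,\sigma_q\in V_1$ such that the
$u_i=\sigma_i/\sigma_0$ are local coordinates of $Z'$ centred at $y$. Since $T\to Z'$
is smooth at $p$, their pull-backs extend to local coordinates $(z,u)$ of $E'$ at $p$
in which $z_1,\dots,z_r$ define the components containing $T$. Set $w_i=0$ for $i>r$.

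Order the monomials $z^\alpha u^\beta$ first by $\langle w,\alpha\rangle$, then by
$|\beta|$, and then lexicographically. For $0\ne s\in V_l$, take the least exponent in
the expansion of $s/\sigma_0^l$ at $p$, and let $S_l$ be the set of these exponents.
Then $\#S_l=N_l$ and $S_l+S_{l'}\subseteq S_{l+l'}$. If $s$ has exponent
$(\alpha,\beta)$, then $v(s)=\langle w,\alpha\rangle$.

A basis of $V_l$ with distinct exponents is adapted to the filtration by $v$, so it
minimizes $\Phi_l(v,\cdot)$. Put $\omega_\alpha=\exp(-t\langle w,\alpha\rangle/k)$.
Testing $\varphi_{k'}$ on the large valuation $(k'/k)v$, we get
\[
\varphi_k=\ee^{A(v)}\sum_{(\alpha,\beta)\in S_k}\omega_\alpha,\qquad
\varphi_{k'}\leq\ee^{A(v)}\sum_{(\alpha,\beta)\in S_{k'}}\omega_\alpha .
\]
Therefore
\begin{equation}\label{eq:double}
\sum_{S_{k'}}\omega_\alpha\geq\ee^{-1}\sum_{S_k}\omega_\alpha .
\end{equation}

\emph{The slices.} Let $F_l(\alpha)=\{\beta\in\NN^q\mid(\alpha,\beta)\in S_l\}$ and
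$R_l(\alpha)=(q!\,\#F_l(\alpha))^{1/q}$. The restriction of $s/\sigma_0^l$ to $T$ is
a power series in $u$ alone. So $\#F_l(0)$ is the Hilbert function of $Z'$ in degree
$l$.

Project $Z'$ birationally onto a hypersurface in $\PP^{q+1}$. Since $x\in Z'$, its
degree is at least $\delta_q$, and for $l\geq\delta_q$ we obtain
\[
\#F_l(0)\geq\binom{l+q+1}{q+1}-\binom{l-\delta_q+q+1}{q+1}.
\]
This bound does not depend on $Z'$. Setting $b=R_{k-k'-q}(0)$, we find
\begin{equation}\label{eq:b}
b\geq(1-o(1))\frac{k}{d+1}\cdot\frac q{\tau_q}\geq(1-o(1))\frac{3k}{2t}.
\end{equation}

Products of the $\sigma_i$ show that $\{0,1\}^q\subseteq F_q(0)$. Hence
\[
F_k(\alpha)\supseteq F_{k'}(\alpha)+F_{k-k'-q}(0)+\{0,1\}^q .
\]
For non-empty finite sets $F,F'\subseteq\NN^q$, the Brunn--Minkowski inequality for
$F+[0,1]^q$ and $F'+[0,1]^q$ reads
\[
\#(F+F'+\{0,1\}^q)^{1/q}\geq(\#F)^{1/q}+(\#F')^{1/q}.
\]
Thus $R_{k'}(\alpha)\leq(R_k(\alpha)-b)_+$ for all $\alpha$.

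Let $\EE$ be the expectation on $S_k$ with weights proportional to $\omega_\alpha$,
and write $R=R_k(\alpha)$. We have $\theta(1-\theta)^q\leq1/(2q+2)$ on $[0,1]$. So
\eqref{eq:double} gives
\[
\ee^{-1}\leq\EE\,(1-b/R)_+^q\leq\frac{\EE\,R}{2(q+1)b}.
\]
Among subsets of $\RR_{\geq0}^q$ of given volume, a standard simplex minimizes the
mean of the sum of the coordinates. Applied to $F_k(\alpha)+[0,1]^q$, this shows that
the mean of $|\beta|$ on $F_k(\alpha)$ is at least $qR/(q+1)-q/2$. With \eqref{eq:b},
and since $3>\ee$, we conclude for large $k$ that
\begin{equation}\label{eq:mean}
\EE\,|\beta|\geq\frac{2qb}{\ee}-\frac q2>\frac{qk}{t}.
\end{equation}

\emph{The perturbation.} Let $\bs$ be a basis of $V_k$ with distinct exponents. Let
$v_\eta$ be the monomial valuation with weights $w_1,\dots,w_r$ on $z_1,\dots,z_r$ and
weight $\eta>0$ on each $u_i$. Its centre contains $p$, and $A(v_\eta)=A(v)+q\eta$.
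For small $\eta$, a member of $\bs$ with exponent $(\alpha,\beta)$ has value
$\langle w,\alpha\rangle+\eta|\beta|$. The derivative of $\log\Phi_k(v_\eta,\bs)$ at
$\eta=0$ is therefore $q-(t/k)\EE|\beta|$, which is negative by \eqref{eq:mean}. Take
$v_y=v_\eta$ with $\eta$ small.
\end{proof}

\subsection{From weighted bases to divisors}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Fix $k$ and $Z'$ as in Lemma~\ref{lem:improve}, and write $N=N_k$. Call a vector
$\ell\in\QQ^N$ \emph{light} if $\ell_1\geq\dots\geq\ell_N$ and
$\sum\ee^{-\ell_i}<\varphi_k$. Since $\varphi_k\leq N$, a light vector has $\ell_1>0$.
So the rational polytope
\[
P_\ell=\Big\{p\in\RR_{\geq0}^N\ \Big|\ \sum p_i=1,\ \sum p_i\ell_i\geq0\Big\}
\]
is non-empty. For each light $\ell$ fix an integer $m>t$ such that $mP_\ell$ has
integral vertices and $\mathscr I_Z\otimes\sO_X(mkL)$ is globally generated. Put
$\gamma=t/(mk)<1$.

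Given a basis $\bs$ of $V_k$, let $\fb\subseteq\sO_Z$ be the ideal generated by the
monomials $\prod s_i^{p_i}$, where $p$ runs over the lattice points of $mP_\ell$. Let
$\fa\subseteq\sO_X$ be its preimage. Then $\fa\otimes\sO_X(mkL)$ is globally
generated. As $\ell$ is non-increasing, $\fa$ depends only on $\ell$ and on the
complete flag defined by $\bs$. For every valuation $v$, linear programming duality
gives
\begin{equation}\label{eq:LP}
\gamma\,v(\fb)=\min_{p\in P_\ell}\sum_ip_i\frac tk\,v(s_i)
=\max_{\kappa\geq0}\ \min_i\Big(\frac tk\,v(s_i)-\kappa\ell_i\Big).
\end{equation}

We first arrange that $(X,\Delta+\fa^\gamma)$ is not log canonical at $x$. Take $y$,
$v_y$ and $\bs$ from Lemma~\ref{lem:improve}. After reordering $\bs$, there is a light
$\ell$ with $\ell_i<(t/k)v_y(s_i)-A(v_y)$ for all $i$. Then
$\gamma\,v_y(\fb)>A(v_y)$ by \eqref{eq:LP}. By Lemma~\ref{lem:adj}(i), applied to a
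general member, $(X,\Delta+\fa^\gamma)$ is not log canonical at $y$.

For fixed $\ell$ and $j\geq2$, consider the set of $y\in Z'$ such that, for some flag,
the log canonical threshold of $\Delta+\fa^\gamma$ at $y$ is at most $1-1/j$. This set
is closed, by semicontinuity and completeness of the flag variety. These countably
many closed sets cover a dense open subset of $Z'$. One of them therefore equals $Z'$,
and so contains $x$. We fix the corresponding $\ell$ and a corresponding basis $\bs$.

Next we claim that no large divisorial valuation $v$ satisfies
$A(v)\leq\gamma\,v(\fb)$. Otherwise \eqref{eq:LP} provides $\kappa\geq0$ with
\[
\frac tk\,v(s_i)-\kappa\ell_i\geq A(v)\qquad\text{for all }i.
\]
Since $A(v)>0$ and some $v(s_i)$ vanishes, $\kappa>0$. Then
$\Phi_k(v/\kappa,\bs)\leq\sum\ee^{-\ell_i}<\varphi_k$, a contradiction. Consequently
the image $W\subseteq Z$ of the non-klt locus of $(E,B|_E+(f^*\fb)^\gamma)$ has
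dimension at most $d/2$ at $x$.

Let $G$ be $\gamma$ times a general member of $|\fa\otimes\sO_X(mkL)|$, so that
$G\sim_\QQ tL$. For small $\epsilon$, the pair $(X,(1-\epsilon)\Delta+G)$ is not log
canonical at $x$. It is klt on $U\setminus Z$, where $\fa$ is trivial. It is klt at
the points of $(Z\cap U)\setminus W$ by Lemma~\ref{lem:adj}(ii). This finishes the
proof.
\end{proof}

\section{Degrees of subvarieties and Schubert classes}

We return to $X=\Gamma\backslash\Omega$ and the notation of \S\ref{ss:dual}. A
subscript $j$ refers to the factor $\Omega_j$.

\subsection{Positivity}

\begin{proposition}\label{prop:pos}
Let $Z\subseteq X$ be a subvariety of dimension $d$, and let
$\alpha\in H^{2d}(\check\Omega,\RR)$ be effective. Then $(\alpha_X\cdot Z)\geq0$. If
$\Gamma$ is irreducible, $\alpha\neq0$, and $Z$ passes through a very general point,
then $(\alpha_X\cdot Z)>0$.
\end{proposition}

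\begin{remark}\label{rem:AS}
We use the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} in the following form.
Suppose that $\Gamma$ is arithmetic. Let $S\subseteq\check\Omega$ and $Z\subseteq X$
be subvarieties with $\dim S+\dim Z=n$, and let $\widetilde Z\subseteq\Omega$ be the
preimage of $Z$. Then every positive-dimensional component of $S\cap\widetilde Z$
maps into a proper weakly special subvariety of $X$.

If $\Gamma$ is moreover irreducible, then the underlying adjoint group is
$\QQ$-simple. In that case a proper weakly special subvariety containing a Hodge
generic point is a point. The points that are not Hodge generic form a countable
union of proper subvarieties.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
We may assume that $\alpha$ is the class of a Schubert variety $S$. Its invariant
representative $\omega$ is the average over $g\in G_u$ of the currents of integration
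along $gS$. By the kinematic formula \cite{Ho}, the value of $\omega$ on a complex
$d$-plane $\Pi\subseteq T_o\check\Omega$ is a positive multiple of the average of
\[
\big|\det\big(\Pi\to T_o\check\Omega/T_o(gS)\big)\big|^2
\]
over the $g\in G_u$ with $o\in gS_{\rm reg}$. This proves the first assertion.

It also shows that $\omega$ vanishes on $\Pi$ only if no $G_u$-translate of
$S_{\rm reg}$ through $o$ is transverse to $\Pi$. The same then holds for
$G_\CC$-translates. Indeed, the stabilizer of $o$ in $G_\CC$ acts on $T_o\check\Omega$
through a group in which $K_o$ is Zariski dense.

Now let $\Gamma$ be irreducible. If $\Omega$ is a ball, then $\alpha$ is a positive
multiple of $c_1(\check\Omega)^d$, and there is nothing to prove. Otherwise $\Gamma$
is arithmetic by Margulis's theorem \cite{Ma}. Suppose that $Z$ contains a Hodge
generic point and that $(\alpha_X\cdot Z)=0$. Since $G\subseteq G_\CC$ acts
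transitively on $\Omega$, no $G_\CC$-translate of $S_{\rm reg}$ meets
$\widetilde Z_{\rm reg}$ transversally at any point. Consider the complex manifold
\[
I=\{(g,z)\in G_\CC\times\widetilde Z_{\rm reg}\mid z\in gS_{\rm reg}\},
\]
which has dimension $\dim G_\CC$. The projection $I\to G_\CC$ is nowhere a local
isomorphism, so none of its fibres has an isolated point.

Choose $z\in\widetilde Z_{\rm reg}$ over a Hodge generic point, and choose $g$ with
$(g,z)\in I$. Then $gS\cap\widetilde Z$ has a positive-dimensional component through
$z$. This contradicts Remark~\ref{rem:AS}.
\end{proof}

\subsection{Integrality}
The lattice $\Gamma$ need not act on the bundles $\sE_j$, so Schur classes need not be
integral on $X$. Their denominators are nevertheless small.

\begin{lemma}\label{lem:int}
Let $J\subseteq\{1,\dots,r\}$, and let $\lambda_j$ be a partition for each $j\in J$.
Let $\xi$ be a monomial in the classes $c_1(\check\Omega_1),\dots,c_1(\check\Omega_r)$.
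Put
\[
\alpha=\xi\cdot\prod_{j\in J}N_j\,s_{\lambda_j}(\sE_j^*).
\]
Then $(\alpha_X\cdot Z)$ is an integer for every subvariety $Z\subseteq X$ of the
appropriate dimension.
\end{lemma}

\begin{proof}
The group $G$ acts on the projective space of lines $\PP(V_j)$, so we can form
\[
\pi\colon P=\Gamma\backslash\Big(\Omega\times\prod_{j\in J}\PP(V_j)\Big)\to X .
\]
The centre of the simply connected group acts trivially on
$\sE_j\boxtimes\sO_{\P\!P}(1)$, where $\sO_{\P\!P}(1)$ is the hyperplane bundle of
$\PP(V_j)$. Hence this bundle descends to a bundle $\mathscr F_j$ on $P$. The tangent
bundle of $\PP(V_j)$ also descends, to a bundle $\mathscr T_j$. The number
\begin{equation}\label{eq:int}
\int_{\pi^{-1}Z}\pi^*\xi_X\cdot
\prod_{j\in J}s_{\lambda_j}(\mathscr F_j)\,c_{N_j-1}(\mathscr T_j)
\end{equation}
is therefore an integer.

We may compute it after a finite \'etale cover of $X$. By Selberg's lemma, we can
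choose the cover so that the lattice lifts to the simply connected group. Then $V_j$
becomes a flat bundle, and $\sE_j$ and the hyperplane bundle descend separately. Let
$h_j$ be the class of the latter. Rationally, $h_j^{N_j}=0$, and the Euler sequence
gives $c_{N_j-1}(\mathscr T_j)=N_jh_j^{N_j-1}$. Moreover
$s_{\lambda_j}(\mathscr F_j)\equiv\pi^*s_{\lambda_j}(\sE_j^*)_X$ modulo $h_j$. Thus
\eqref{eq:int} equals $(\alpha_X\cdot Z)$.
\end{proof}

\subsection{Lower bounds}
We first record what \eqref{eq:hook} gives for one factor.

\begin{lemma}\label{lem:hooks}
Let $\Omega$ be irreducible and $1\leq d\leq n$.
\begin{enumerate}
\item[(i)] If $|\lambda|=d$ and $s_\lambda\neq0$, then
\[
\frac{\iota^d}{NH_\lambda}\geq\frac14\Big(\frac{\iota}{\min(d,4\iota)}\Big)^{d-1}
\geq4^{-d}.
\]
\item[(ii)] If $d\geq4$, there is a partition $\lambda$ of $d$ with $s_\lambda\neq0$
and
\[
\frac{\iota^d}{NH_\lambda}\geq6^{-d}\Big(\frac nd\Big)^{d/4}.
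\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One hook has length $1$, the others have length at most $\min(d,4\iota)$, and
$N\leq4\iota$.

(ii) Put $\theta=\sqrt{d/n}$. We find $\lambda\subseteq\Lambda$ of size $d$ with all
hooks of length at most $3\iota\theta$.

In the first row of the table, take $\lambda$ inside the
$\lceil p\theta\rceil\times\lceil q\theta\rceil$ rectangle. Its hooks have length at
most $\iota\theta+1$, and $\iota\theta\geq2$.

In the second and third rows, take $\lambda$ inside the smallest staircase
$(a,\dots,1)$ with at least $d$ boxes. Its hooks have length at most
$2a-1<\sqrt{8d}$, and $\iota\geq\sqrt n$.

In the remaining rows, take $\lambda=(d)$. Then
$d=n\theta^2\leq\frac32\iota\theta$.

By Remark~\ref{rem:nonzero}, $s_\lambda\neq0$ in each case. Since $N\leq3n$ and
$3d\leq2^d$,
\[
\frac{\iota^d}{NH_\lambda}\geq\frac{3^{-d}}{3d}\Big(\frac nd\Big)^{d/2-1}
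\geq6^{-d}\Big(\frac nd\Big)^{d/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem D]
We use the expansion
\begin{equation}\label{eq:prod}
\frac{c_1(\check\Omega)^d}{d!}
=\sum_{d_1+\dots+d_r=d}\ \prod_j\frac{c_1(\check\Omega_j)^{d_j}}{d_j!}.
\end{equation}

(i) Substitute \eqref{eq:hook} for each factor with $d_j>0$. This writes
$c_1(\check\Omega)^d/d!$ as a combination of the classes
$\prod_{d_j>0}N_js_{\lambda_j}$. By Lemma~\ref{lem:hooks}(i), the non-zero ones have
coefficient at least $4^{-d}$. Their degrees on $Z$ are non-negative integers, by
Proposition~\ref{prop:pos} and Lemma~\ref{lem:int}. These degrees do not all vanish,
because $K_X$ is ample.

(ii) For $0\leq a\leq n_j$, define a class $\alpha_j(a)$ and a number $\beta_j(a)$ as
follows. If $a\leq3$, they are $c_1(\check\Omega_j)^a$ and $1/a!$. If $a\geq4$, they
are $N_js_\lambda$ and $\iota_j^a/(N_jH_\lambda)$, with $\lambda$ the partition of $a$
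from Lemma~\ref{lem:hooks}(ii). In both cases
$c_1(\check\Omega_j)^a/a!-\beta_j(a)\alpha_j(a)$ is effective.

Let $u=\lfloor d/4\rfloor$. If $\sum d_j=4u$ and $d_j\leq n_j$, then the class
$c_1(\check\Omega)^{d-4u}\prod\alpha_j(d_j)$ is effective and non-zero. Its degree on
$Z$ is a positive integer, by Proposition~\ref{prop:pos} and Lemma~\ref{lem:int}.
Applying \eqref{eq:prod} in degree $4u$, we obtain
\begin{equation}\label{eq:sum}
(K_X^d\cdot Z)\geq(4u)!\sum_{d_1+\dots+d_r=4u}\ \prod_j\beta_j(d_j).
\end{equation}

To estimate the sum, cut $\{1,\dots,n\}$ into consecutive intervals of lengths
$n_1,\dots,n_r$. Independently, mark $\lfloor n/4\rfloor$ disjoint blocks of four
consecutive integers. A choice of $u$ blocks determines a tuple $(d_j)$ with sum $4u$,
where $d_j$ counts the chosen integers in the $j$-th interval.

At most two blocks meet the $j$-th interval without lying in it. So, for given $d_j$,
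the number of ways of choosing among the blocks that meet this interval is $1$ if
$d_j=0$, and at most $3$ if $1\leq d_j\leq3$. If $d_j\geq4$, it is at most
\[
4\max_{a\leq d_j/4}\binom{\lfloor n_j/4\rfloor}{a}
\leq4\Big(\frac{\ee\,n_j}{d_j}\Big)^{d_j/4}.
\]
As $6(4\ee)^{1/4}<11$, this number is at most $11^{d_j}\beta_j(d_j)$ in all cases. The
sum in \eqref{eq:sum} is therefore at least
\[
11^{-4u}\binom{\lfloor n/4\rfloor}{u}
\geq11^{-d}\max\Big(1,\frac n{2d}\Big)^{u}
\geq11^{-d}\Big(\frac n{2d}\Big)^{d/7}.
\]
Finally $(4u)!\geq d^{-3}(d/\ee)^d$, and $d^{3/d}\leq4^{3/4}$ for $d\geq4$. The claim
follows from $11\cdot\ee\cdot4^{3/4}\cdot2^{1/7}<100$.
\end{proof}

\begin{remark}\label{rem:irred}
If $\Omega$ is irreducible, the proof of (i), with the first inequality of
Lemma~\ref{lem:hooks}(i), gives $(K_X^d\cdot Z)\geq\frac14\,d!\,(\iota/d)^{d-1}$ for
every subvariety $Z$ of dimension $d\leq\iota$.
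\end{remark}

\section{Applications to pluricanonical maps}

\subsection{A Lefschetz-type argument}
Theorem~C concerns a single point. We pass to pairs of points and to tangent vectors by
multiplying three sections on an \'etale cover and taking the trace. Products of
sections on covers are used in a similar way in \cite[Chapter 16]{Ko1}.

\begin{proposition}\label{prop:lef}
Let $X$ be a compact locally symmetric variety, and let $X^\circ\subseteq X$ be a
subset on which $\Sigma(K_X;\cdot)\leq\Sigma$. If $m\geq18\Sigma+6$, then $|mK_X|$
separates every subscheme of length two supported in $X^\circ$.
\end{proposition}

\begin{proof}
Let $a=\lfloor6\Sigma\rfloor+2$, so that $m\geq3a$. The group $\Gamma$ is residually
finite, so $X$ has finite \'etale covers of arbitrarily large injectivity radius. By
\cite{HT}, there is such a cover $\pi\colon X'\to X$ on which $aK_{X'}$ is very ample.

Let $x\in X^\circ$. Pull back the divisor given by Theorem~C for $L=K_X$. Every point
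of $\pi^{-1}(x)$ is isolated in the non-klt locus of the pull-back. By Nadel vanishing,
\begin{equation}\label{eq:fibre}
|lK_{X'}|\text{ separates the fibre }\pi^{-1}(x)\text{ for all }l\geq a.
\end{equation}
Fix $x'\in\pi^{-1}(x)$. Choose $s\in H^0(X',(m-2a)K_{X'})$ that is non-zero at $x'$
and vanishes on the rest of the fibre. We use the trace map
$\operatorname{Tr}\colon H^0(X',mK_{X'})\to H^0(X,mK_X)$.

\emph{Two points.} Let $y\in X^\circ\setminus\{x\}$. We construct a section $s'$ of
$2aK_{X'}$ that vanishes on $\pi^{-1}(y)$ but not at $x'$. If $aK_{X'}$ has such a
section, take its square.

Otherwise evaluation at $x'$ is a linear combination of the evaluations at the points
$y_i$ of $\pi^{-1}(y)$. By \eqref{eq:fibre}, there are sections $t_i$ of $aK_{X'}$
dual to these points, and the coefficients of the combination are the $t_i(x')$. Since
$aK_{X'}$ is very ample, at least two coefficients are non-zero, say those with indices
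$1$ and $2$. Take $s'=t_1t_2$.

In either case $\operatorname{Tr}(ss')$ vanishes at $y$ and not at $x$.

\emph{Tangent vectors.} Let $\xi\neq0$ be a tangent vector at $x$, and lift it to
$x'$. Choose a section $t$ of $aK_{X'}$ that vanishes at $x'$ and has non-zero
derivative along $\xi$. Choose another section $t'$ that is non-zero at $x'$ and
vanishes on the rest of the fibre. Then $stt'$ vanishes to order at least two at the
points of $\pi^{-1}(x)\setminus\{x'\}$. So $\operatorname{Tr}(stt')$ vanishes at $x$
and has non-zero derivative along $\xi$. Finally, $\operatorname{Tr}(st'^2)$ does not
vanish at $x$.
\end{proof}

\subsection{Proofs of the main theorems}
Here $\tau_q$ is computed for $L=K_X$. Since $K_X$ is an ample Cartier divisor, we
always have $\tau_q\leq q$.

\begin{proof}[Proof of Theorem A]
At a very general point $x$, Theorem~D(ii) gives $\tau_q\leq100(q/n)^{1/7}$ for
$q\geq4$. The blocks $\{1\}$ and $\{2,3\}$ contribute at most $4$, so
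\[
\Sigma(K_X;x)\leq4+100+\frac{100}{1-2^{-1/7}}<1165 .
\]
We have $18\cdot1165+6<21000$. By Proposition~\ref{prop:lef}, the map given by
$|mK_X|$ is defined, injective and immersive outside a countable union of proper
subvarieties. It is thus generically finite. A very general fibre avoids this union,
so the map has degree one.
\end{proof}

\begin{proof}[Proof of Theorem B]
(i) By Theorem~D(i), $\tau_q\leq4\ee<11$ at every point. There are at most
$\log_2(2n)$ dyadic blocks, so $\Sigma(K_X;x)\leq11\log_2(2n)$. Apply
Proposition~\ref{prop:lef} with $X^\circ=X$.

(ii) Remark~\ref{rem:irred} gives $\tau_q\leq6\sqrt{q/\iota}$ for $2\leq q\leq\iota$.
So the blocks whose indices are all at most $\iota$ contribute at most
$1+6/(1-2^{-1/2})<22$. Since $n\leq2\rho\iota$, there are at most $\log_2\rho+3$ other
blocks, and each contributes at most $11$. Hence
$\Sigma(K_X;x)\leq55\log_2(2\rho)$ for all $x$, and Proposition~\ref{prop:lef} applies
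again.
\end{proof}

\begin{remark}
The irreducibility of $\Gamma$ is used only for the strict inequality in
Proposition~\ref{prop:pos}, and through it in Theorem~D(ii). Both fail for a product of
curves of genus two, where a product of $d$ of the factors has degree $2^dd!$ however
large $n$ is. We do not know whether Theorem~A holds for all reducible lattices, or
whether the logarithm in Theorem~B can be removed.
\end{remark}

\end{document}
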